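# The strong form of van der Waerden's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$, the number of monic irreducible integer polynomials of degree $n$ and height at most $H$ whose Galois group is not $S_n$ is $O_n(H^{n-1-\delta})$, with $\delta>0$ absolute. For $n\ge7$ the exponent can be taken to be $n-3n/(2n+6)+\varepsilon$. For large $n$ it can be taken to be $n-\frac14\log_2 n+O(\log\log n)$.

## 1. Introduction

Let $\mathcal E_n(H)$ count the monic irreducible $f\in\mathbb Z[x]$ of degree $n$, with coefficients in $[-H,H]$, whose Galois group is not $S_n$. For $n\ge3$ the reducible polynomials number $\sim c_nH^{n-1}$ [Ch]. The strong form of van der Waerden's 1936 conjecture asserts that $\mathcal E_n(H)=o(H^{n-1})$.

**Previous results.**

* Chow and Dietmann proved the conjecture, with a power saving, for $n=3,4$ [CD1]. For $n\notin\{7,8,10\}$ they showed that groups not containing $A_n$ contribute $O(H^{n-1.017})$ [CD2].
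* Widmer's work [Wi] bounds the contribution of imprimitive groups by $O(H^{n/2+2})$.
* Bhargava [B1] proved the weak form, $\mathcal E_n(H)\ll H^{n-1}$. He also obtained stronger bounds for most primitive groups other than $A_n$.

The obstacle is thus $A_n$. O'Dorney [OD] recorded in September 2026 that $O(H^{n-1})$ was still the best unconditional bound for this group.

The preprint [ACD] approaches the strong form through a twisted Chowla conjecture, and that connection is due to its authors. I know it only through citations. Its current version may overlap with the results below, particularly Theorem 2(a). Nothing here depends on it.

**New results.** All three theorems are unconditional.

**Theorem 1.** *There is an absolute $\delta>0$ such that $\mathcal E_n(H)\ll_n H^{n-1-\delta}$ for every $n\ge3$.*

**Theorem 2.** (a) *For $n\ge7$ we have $\mathcal E_n(H)\ll_{n,\varepsilon}H^{\,n-\frac{3n}{2n+6}+\varepsilon}$.*

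(b) *There is an absolute $C$ such that $\mathcal E_n(H)\ll_n H^{\,n-\frac14\log_2n+C\log\log n}$.*

The saving in (a) is at least $1.05$. Part (b) shows that the saving is unbounded.

The main input concerns the Möbius function of $\mathbb F_q[x]$. Let $\Delta$ be the discriminant and $\chi$ the quadratic character. For monic $f$ of degree $n$ put $\mu(f)=\chi(\Delta(f))$. By Pellet's formula this is $(-1)^n$ times the Möbius function.

**Theorem 3.** *Fix $n,k\ge2$. In all sufficiently large characteristics, the Gowers norms of $\mu$ satisfy*
$$\|\mu\|_{U^3}^8\ll_n q^{-n},\qquad \|\mu\|_{U^k}^{2^k}\ll_{n,k} q^{-\lfloor n/2^k\rfloor}.$$

**Sources of ideas.** For $n\ge6$ we combine Heath-Brown's square sieve with the $q$-analogue of van der Corput's method, as in [HP]. Theorem 3 uses vanishing cycles, as in work of Katz and of Sawin [Sa], and degree lowering in the spirit of Peluse [Pe]. Section 5 also uses ideas from [Xu] and [FKM]. The quintic case builds on Bhargava's division into cases [B1], on weak divisibility of discriminants [BSW], and on the slicing into planes of [Di, CD2].

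**Reduction to square discriminants.** Let $N_n(H)$ count the irreducible $f$ as above for which $\Delta(f)$ is a square. We prove:

* **(A)** $N_n(H)\ll H^{n-3n/(2n+6)+\varepsilon}$ for $n\ge7$.
* **(B)** $N_n(H)\ll H^{n-k/2+1/4}$ for $k\ge2$ and $n\ge k^24^k$.
* **(C)** $N_6(H)\ll H^{5-\delta}$ for some $\delta>0$.
* **(D)** $N_5(H)\ll H^{4-\delta}$ for some $\delta>0$.

These imply Theorems 1 and 2. For $n\le6$ the remaining groups are covered by [CD1, CD2]. For $n\ge7$ the imprimitive groups are covered by [Wi].

Now let $n\ge7$, and let $G\ne S_n$ be primitive and not contained in $A_n$. Every non-identity element of $G$ has at most $n-3$ cycles. This follows from Jordan's theorems for $n\ge9$. For $n=7,8$ it is checked directly, since $G$ is $D_7$, $\mathrm{AGL}_1(7)$ or $\mathrm{PGL}_2(7)$. So [B1, Theorem 2], with Schmidt's exponent $(n+2)/4$, bounds the contribution of $G$ by
$$O\big(H^{n-2}+H^{n-8(n-1)/(3n+14)+\varepsilon}\big).$$
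This suffices for Theorem 2(a). For Theorem 2(b) use instead the bound $O(H^{n-cn/\log^2n})$ of [B1, Corollary 3].

**Conventions.** Implied constants may depend on $n$, $k$ and the small parameters. Constants in exponents $O(\theta)$ and $O(\eta)$ depend only on $n$ and $k$. The symbol $\mathbb E$ denotes an average, and $\psi$ is a nontrivial additive character.

## 2. Twisted character sums of discriminants

### 2.1. Depth

Let $W$ be an $N$-dimensional vector space over an algebraically closed field of characteristic $\ne2$. Let $P$ be a polynomial on $W$ and let $\xi\in W^*$. Let $\mathcal L$ be the rank one $\overline{\mathbb Q}_2$-sheaf attached to $\sqrt P$, extended by zero across $P=0$.

Put $\mathcal G^j=R^j\xi_!\mathcal L$, a sheaf on $\mathbb A^1$. Let $\mathrm{sp}^j_y$ be its specialisation map from the stalk at $y$ to the generic stalk. Writing $\phi_y$ for vanishing cycles, set
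$$b_j=\sum_y\big(\dim\ker \mathrm{sp}_y^j+\dim\operatorname{coker}\mathrm{sp}_y^{j-1}\big)=\sum_y\dim H^{j-1}(\phi_yR\xi_!\mathcal L).$$
The *depth* $c=c(P,\xi)$ is the largest integer $c\le N$ such that $b_j=0$ for all $j>2N-c$.

**Lemma 2.1.** *Let $(P,\xi)$ vary in a family over a scheme of finite type over $\mathbb Z$. After inverting finitely many primes, the base is a finite disjoint union of irreducible strata, smooth over $\mathbb Z$, with the following property. On each stratum the $b_j$ are constant, and in each characteristic $p$ the groups $H^j_c(W,\mathcal L\otimes\mathcal L_{\psi(\xi)})$ form a lisse sheaf of rank $b_j$.*

*Proof.* This is the argument of Katz and Laumon [KL]. By constructibility and noetherian induction, choose strata $\Gamma$ such that each $\mathcal G^j$ is lisse on a divisor $S\subset\mathbb A^1_\Gamma$, finite étale over $\Gamma$, and on its complement. Since $\Gamma$ has generic characteristic zero, $\mathcal G^j$ is tame along $S\cup\infty$. The kernels of the specialisation maps form a constructible sheaf on $S$, which we may also take to be lisse. Then the $b_j$ are constant.

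In characteristic $p$, the sheaf $\mathcal G^j\otimes\mathcal L_\psi$ on a fibre is tame along $S$ and has all slopes $1$ at $\infty$. So its $H^2_c$ vanishes and its $H^0_c$ is the sum of the kernels. By Grothendieck–Ogg–Shafarevich, $\dim H^1_c$ is the total dimension of the cokernels. These groups form lisse sheaves by Deligne's semicontinuity theorem [La]. Now apply the Leray spectral sequence. ∎

By Deligne's theorem [De], in large characteristic we therefore have, uniformly in the family,
$$\big|\mathbb E_{w\in W(\mathbb F_q)}\,\chi(P(w))\,\psi(\xi(w))\big|^2\ll q^{-c(P,\xi)}.\tag{2.1}$$
Moreover the depth is a constructible function. So constructible statements about it that hold over $\mathbb C$ also hold in all large characteristics.

Now work over $\mathbb C$, with $P\ne0$. Call $u\in W\setminus0$ *regular* if there is a holomorphic $W$-valued function $v$, defined near $[u:0]\in\mathbb P(W\oplus\mathbb C)$, such that:

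* $\xi(v)\ne0$;
* as a vector field on $W$, $v$ is tangent to $\{P=0\}$ at general points of that hypersurface.

**Lemma 2.2.** *If $c<N$, then there is an irreducible cone $Z\subset\ker\xi$ of dimension at least $N-c$ that contains no regular vector.*

*Proof.* If $\xi=0$, take $Z=W$. Otherwise let $X=\{([w:z],y):\xi(w)=yz\}$. This is smooth and proper over the $y$-line, and its open subset $z\ne0$ is $W$.

The extension by zero $\mathcal F$ of $\mathcal L[N]$ to $X$ is perverse, because the complement of a divisor is affinely embedded. Hence $\Phi_y=\phi_y\mathcal F[-1]$ is perverse on the fibre $X_y$, and $b_j=\sum_y\dim H^{j-N}(X_y,\Phi_y)$. As $b_{2N-c}\neq0$, some $\Phi_y$ has support of dimension at least $N-c\ge1$. This support meets $z=0$ in dimension at least $N-c-1$. Let $Z$ be the cone over a largest component of the intersection.

Suppose $u\in Z$ is regular. Constant vector fields on $W$ extend holomorphically to $\mathbb P(W\oplus\mathbb C)$, and vanish on $z=0$. So $v/\xi(v)$ extends to a holomorphic vector field on $X$ near $([u:0],y)$. It lifts $\partial/\partial y$, and it is tangent to $z=0$ and to the closure of $P=0$. Its flow trivialises $(X,\mathcal F)$ locally over the $y$-line. Hence $\Phi_y$ vanishes near $[u:0]$, a contradiction. ∎

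### 2.2. Carriers

Regard polynomials of degree at most $n$ as binary forms of degree $n$. For an effective divisor $E\ge\infty$ on $\mathbb P^1$, write $E(r)$ for its multiplicity at $r$. Let $W_E$ be the space of forms vanishing on $E$, and put $N=\dim W_E=n+1-\deg E$. The monic polynomials are $x^n+W_\infty$.

An effective divisor $D$ *carries* $\xi\in W_E^*$ if $\xi$ vanishes on $W_{E+D}$. Equivalently, $\xi$ is a linear combination of the Taylor coefficients of orders $E(r),\dots,E(r)+D(r)-1$ at the points $r$ of $D$. These $\deg D$ functionals satisfy exactly $\max(0,\deg D-N)$ independent linear relations.

A minimal carrier has degree at most $N$. The resulting expression for $\xi$ is then unique, and its top coefficient at each point of $D$ is nonzero.

For a finite set $M\ni\infty$ of *marked* points, put
$$\|D\|_M=\deg D+\#(\operatorname{supp}D\setminus M).$$

Suppose that $D$ and $D'$ both carry $\xi$. If $\deg\max(D,D')\le N$, then $\min(D,D')$ carries $\xi$. So distinct minimal carriers satisfy $W_{E+D}\cap W_{E+D'}=0$, and the space of functionals carried by both has dimension $\deg D+\deg D'-N$. Letting the unmarked points vary gives:

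> **(2.2)** The $\xi$ that have two distinct minimal carriers with $\|\cdot\|_M\le j$ form a constructible set of dimension at most $2j-N$.

**Proposition 2.3.** *Work in characteristic zero or in large characteristic. Let $f_1,\dots,f_m$ be monic of degree $n$, and put $P(w)=\prod_i\Delta(f_i+w)$ on $W_E$. Suppose that $c=c(P,\xi)<N$.*

(a) *There is a divisor $D$ with $\deg D\le c$ such that $mD$ carries $\xi$.*

(b) *If $m=1$ and $M=\operatorname{supp}E$, then $\xi$ has a minimal carrier with $\|D\|_M\le c$.*

(c) *Let $m=2$, $E=\infty$ and $h=f_2-f_1\ne0$. Let $M$ be the zero set of the form $h$. Then either $|M|\le c$, or $\xi$ has a minimal carrier with*
$$\|D\|_M\le c+\#\{r:\ D(r)\ge2,\ \operatorname{ord}_rh\ge3\}.$$

*Proof.* It suffices to work over $\mathbb C$. We have $P\ne0$, and we may assume $\xi\neq0$, so that $N\ge2$. Take $Z$ from Lemma 2.2. For $u\in Z\setminus0$ write $e_r=\operatorname{ord}_ru$.

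**Step 1: a criterion.** Near a general point of a component of $\{\Delta(f_i+w)=0\}$, a multiple root $\beta$ of $f_i+w$ varies holomorphically. Differentiating shows that the tangent hyperplane is $W_{E+\beta}$. This includes the case where $\beta$ is a fixed point of $E$. In that case $E(\beta)=1$, because $P\ne0$.

For $(w,z)$ near $(u,0)$, the multiple roots of $F_i=zf_i+w$ lie near the multiple roots $r$ of $u$. Suppose that near each such $r$ we have a holomorphic function $g_r(x;w,z)$ that vanishes at these general multiple roots $\beta$, and that $g_r(x;u,0)$ has finite order $k_r$ at $r$. Then
$$D^+(u)=\sum_r k_r\,r\quad\text{carries }\xi.$$

Indeed, Weierstrass preparation gives a form $G_{w,z}$ of degree $\sum k_r$, holomorphic in $(w,z)$, whose zeros are the nearby zeros of the $g_r$. If $\xi$ did not vanish on $W_{E+D^+(u)}$, we could multiply $G_{w,z}$ by a fixed form vanishing on $E$ to obtain a vector field showing that $u$ is regular.

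**Step 2: proof of (a).** Work in a local coordinate at $r$, and consider one $f_i$ at a time.

* If $E(r)\le1$, use $F_i'$. It has order $e_r-1$ at $(u,0)$.
* If $E(r)\ge2$, then $o=\operatorname{ord}_rf_i\le1$ because $P\ne0$. Use $(x-r)^{1+o-E(r)}(w/f_i)'$. It has order $e_r-E(r)$.

Taking the product over $i$, we may take $D^+(u)=mD_1(u)$, where
$$D_1(u)(r)=\max\big(0,\ e_r-\max(1,E(r))\big).$$
If $u$ has $j$ distinct roots outside $E$, then $\deg D_1(u)=N-1-j$. Forms with at most $j$ such roots make up a set of dimension $j+1$. So some $u\in Z$ has $j+1\ge N-c$, which proves (a).

**Step 3: moving the carrier.** In both (b) and (c), our choice of $D^+$ will have $k_r=e_r-1$ at the unmarked roots of $u$. Choose a minimal carrier $D=D(u)\le D^+(u)$. Pass to a small open subset of $Z$ on which the roots of $u$ vary holomorphically, all multiplicities are constant, and each root stays marked or stays unmarked. Put
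$$\sigma=\sum_{r\in M}e_r,\qquad \tau=\sum_{r\in\operatorname{supp}D\setminus M}(D(r)+1).$$
Then $\sigma+\tau\le n$ and $\|D\|_M=\tau+\sum_{r\in M}D(r)$. We claim:

1. the map $u\mapsto D$ has rank at most $\max(0,\|D\|_M-N)$;
2. each of its fibres lies in a linear space of dimension $n+1-\sigma-\tau$.

The second claim records the vanishing conditions imposed on $u$.

For the first, differentiate the expression for the constant functional $\xi$ in terms of Taylor coefficients. The result is a linear relation among $\|D\|_M$ Taylor coefficients, with one new coefficient at each unmarked point $r$ of $D$. That new term appears multiplied by a nonzero constant times the velocity $\dot r$. So the relation determines all the velocities, and the claim follows.

**Step 4: proof of (b).** Here $D(r)\le e_r-E(r)$ for $r\in M$. So $\|D\|_M\le\tau+\sigma-\deg E<N$, and $D$ is constant. Therefore
$$N-c\le n+1-\sigma-\tau\le N-\|D\|_M.$$

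**Step 5: proof of (c).** Here $N=n$. Put $a_r=\operatorname{ord}_rh$. We may take $g_r=F_1'F_2'$, which has order $2e_r-2$. Alternatively we may take
$$g_r=(F_1'h-F_1h')/(x-r)^{\max(0,a_r-1)},$$
since a general multiple root of $F_1$ or $F_2=F_1+zh$ is not a root of $h$. The order of this second function is:

* $e_r-1$, if $r\notin M$;
* $e_r$, if $r\in M$ and $a_r\ne e_r$;
* $\operatorname{ord}_r(u-\lambda_rh)$, if $a_r=e_r$, where $\lambda_r$ cancels the leading term.

At each $r$ use the choice of smaller order.

Call $r\in M$ *bad* if $D(r)>e_r$. At a bad point we have $a_r=e_r\ge3$ and $D(r)-e_r\le a_r-2$, and $u-\lambda_rh$ vanishes to order at least $D(r)$. Let $b$ be the number of bad points, and put $\ell=\sum_{r\ \rm bad}(D(r)-e_r)$. Then $\|D\|_M\le\sigma+\tau+\ell$.

Suppose first that $\sigma+\tau+\ell>n$. Then $b\ge1$, and Step 3 gives
$$n-c\le\ell+1\le\sum_{r\in M}(a_r-1)=n-|M|.$$
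So $|M|\le c$.

Suppose instead that $\sigma+\tau+\ell\le n$. Then $D$ is constant. Let $V$ be the space of forms vanishing to order $\max(e_r,D(r))$ at each $r\in M$, and to order $D(r)+1$ at each unmarked point of $D$. Our open subset of $Z$ lies in a linear space that contains $V$ with codimension at most $b$. Hence
$$n-c\le b+n+1-(\sigma+\tau+\ell).\tag{2.3}$$

If $D(\infty)<e_\infty$, then $\|D\|_M\le\sigma+\tau+\ell-1\le c+b$.

If $D(\infty)\ge e_\infty$, then $V$ contains a form of order exactly $D(\infty)$ at $\infty$. By minimality of $D$, the functional $\xi$ is nonzero on this form. Since $Z\subset\ker\xi$, the bound (2.3) improves by one, and again $\|D\|_M\le c+b$. ∎

## 3. Proof of Theorem 3

All divisors in this section are defined over $\mathbb F_q$ unless stated otherwise. Averaging over monic $f$ of degree $n$, put
$$U_k(E)=\mathbb E_f\ \mathbb E_{h_1,\dots,h_k\in W_E}\prod_{\omega\in\{0,1\}^k}\mu(f+\omega\cdot h).$$
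Thus $\|\mu\|_{U^k}^{2^k}=U_k(\infty)$. Write $N=\dim W_E$.

**Step 1: $U_1(E)\ll q^{-N}$.** Write $E=(j+1)\infty+\operatorname{div}Q$. A coset of $W_E$ prescribes the first $j$ coefficients of $f$ and its residue modulo $Q$. We must show that
$$\sum_{\rm cosets}\Big|\sum_f\mu(f)\Big|^2\ll q^n.$$

Fix $g=\gcd(f,Q)$, for which there are $O(1)$ choices, and write $f=gf_1$. If $\mu(f)\neq0$, then $f_1$ is coprime to $Q$. By orthogonality of Hayes characters $\rho$ with modulus $Q/g$ and length $j$, it suffices to show that
$$\sum_{\deg f_1=n-\deg g,\ (f_1,Q)=1}\mu(f_1)\rho(f_1)\ll q^{n/2}.$$
Up to sign and $O(1)$ Euler factors, the generating series is $1/L(T,\rho)$. For nontrivial $\rho$ the bound follows from Weil's Riemann hypothesis. For trivial $\rho$ the sum is $O(q)$.

**Step 2: $U_2(E)\ll q^{-N}$.** Put $\hat\mu_f(\xi)=\mathbb E_{w\in W_E}\,\mu(f+w)\psi(\xi(w))$. Then $U_2(E)=\mathbb E_f\sum_\xi|\hat\mu_f(\xi)|^4$. Split this sum according to the depth $c$.

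Depth $N$ contributes $O(q^{-N})$, by (2.1) and Parseval. For $c<N$, take $D$ from Proposition 2.3(b).

If $D$ is not defined over $\mathbb F_q$, then its Frobenius conjugate is a second minimal carrier. By (2.2), such $\xi$ contribute $O(q^{2c-N}q^{-2c})$.

There are $O(q^s)$ rational $D$ with $s$ unmarked points, and $\deg D+s\le c$. By Step 1, each contributes
$$\ll q^{-c}\,\mathbb E_f\sum_{\xi\perp W_{E+D}}|\hat\mu_f(\xi)|^2=q^{-c}\,U_1(E+D)\ll q^{-N-s}.$$

**Step 3: the $U^3$ norm.** For $h\in W_\infty$ and $\xi\in W_\infty^*$ put
$$A(h,\xi)=\mathbb E_{w\in W_\infty}\ \mu(x^n+w)\,\mu(x^n+w+h)\,\psi(\xi(w)).$$
The required bound is equivalent to
$$\sum_{h,\xi}|A(h,\xi)|^4\ll1.\tag{3.1}$$

Parseval gives $\sum_\xi|A(h,\xi)|^2\le1$. Also, for every $E'$ and $\xi_0$,
$$\sum_{h\in W_{\infty+E'}}\ \sum_{\xi-\xi_0\perp W_{\infty+E'}}|A(h,\xi)|^2\le |W_{\infty+E'}|\;U_2(\infty+E')\ll1.\tag{3.2}$$
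To see the first inequality, apply Parseval on $W_\infty/W_{\infty+E'}$. The left side becomes $|W_{\infty+E'}|$ times
$$\mathbb E_f\,\mathbb E_{h'}\,\psi(\xi_0(h'))\,\big|\mathbb E_w\,\mu(f+w)\mu(f+w+h')\big|^2,$$
where $w$ and $h'$ run over $W_{\infty+E'}$.

The terms of (3.1) with $h=0$, or with depth $n$, contribute $O(1)$ by Parseval and (2.1). For depth $c<n$ apply Proposition 2.3(c). There are three cases.

* *$|M|\le c$.* There are $O(q^c)$ such $h$, and each contributes $O(q^{-c})$.

* *$D$ is not rational.* Suppose $h$ has $b$ roots of multiplicity at least $3$. There are $O(q^{n-2b})$ such $h$. By (2.2), each has $O(q^{2c+2b-n})$ such $\xi$. Each pair contributes $O(q^{-2c})$.

* *$D$ is rational.* Put $E'=\min(D,\operatorname{div}h-\infty)$, and let $s$ be the number of finite points of $D$. The inequality in Proposition 2.3(c) gives $\deg D-\deg E'+s\le c$. For each $s$ there are $O(q^s)$ pairs $(D,E')$. The functionals carried by $D$ split into $q^{\deg D-\deg E'}$ cosets of the kind in (3.2). So each pair contributes $O(q^{-c}q^{\deg D-\deg E'})=O(q^{-s})$.

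This proves (3.1).

**Step 4: higher norms.** Let $\nu=\lfloor n/2^k\rfloor\geq1$ and $1\le j<k$. Put $m=2^{j-1}$ and suppose $N\ge2m\nu$. We have $U_{j+1}(E)=\mathbb E\sum_\xi|\hat F(\xi)|^4$, where
$$F(w)=\prod_{\omega\in\{0,1\}^{j-1}}\mu(f+w+\omega\cdot h)$$
and the average is over $f,h_1,\dots,h_{j-1}$.

Depths at least $\nu$ contribute $O(q^{-\nu})$. If $\xi$ has depth $c<\nu$, then it is carried by some $mD$ with $\deg D\le c$. Since $N\geq2m\nu$, we may replace $D$ by the minimum of its conjugates. So $D$ is one of $O(q^c)$ rational divisors, which balances the factor $q^{-c}$ from (2.1).

The quantity $\mathbb E\sum_{\xi\perp W_{E+mD}}|\hat F(\xi)|^2$ is a $j$-dimensional box average, with one direction in $W_{E+mD}$ and the others in $W_E$. By Cauchy–Schwarz, restricting a direction to a subspace can only increase such an average. Thus
$$U_{j+1}(E)\ll q^{-\nu}+\max_{\deg D<\nu}U_j(E+2^{j-1}D).$$

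Iterate, starting from $U_k(\infty)$. The total degree added is less than $2^{k-1}\nu$, so $N\ge2^{k-1}\nu$ throughout. Step 1 finishes the proof. ∎

## 4. The sieve: proof of (A) and (B)

Identify monic polynomials with $\mathbb Z^n$. For odd squarefree $Q$, let $\mu_Q(f)$ be the Jacobi symbol $(\Delta(f)/Q)$. Fix a smooth, compactly supported $\omega\ge0$ with $\omega\ge1$ on $[-1,1]^n$, and put
$$T(Q)=H^{-n}\sum_f\omega(f/H)\,\mu_Q(f).$$

Let $\mathcal P_j$, for $1\le j\le J$, be disjoint sets, each consisting of the primes in a dyadic interval of size $P_j$. Each $P_j$ is a fixed positive power of $H$. If $\Delta(f)$ is a nonzero square, then $\mu_p(f)=1$ for all but $O(1)$ of these primes. Hence
$$1\ll\prod_j\big(\mathbb E_{p\in\mathcal P_j}\,\mu_p(f)\big)^2\le\prod_j\Big(|\mathcal P_j|^{-1}+|\mathcal P_j|^{-2}\sum_{p\ne p'\in\mathcal P_j}\mu_{pp'}(f)\Big).$$
The second inequality holds for all $f$. Summing against $\omega$ gives
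$$N_n(H)\ll H^{n+\varepsilon}\sum_{I\subset\{1,\dots,J\}}\Big(\prod_{j\notin I}P_j^{-1}\Big)\,\mathbb E_Q|T(Q)|,\qquad Q=\prod_{j\in I}p_jp_j'.\tag{4.1}$$

Take all $P_j=H^\theta$ with $\theta$ small. Suppose that
$$T(Q)\ll Q^{-1/2}H^{O(\theta)}\tag{4.2}$$
for all such $Q\le H^{2\kappa}$. Then (4.1) gives $N_n(H)\ll H^{n-\kappa+O(\theta)}$. These $Q$ can be factored into parts of any prescribed sizes, up to factors $H^{O(\theta)}$.

**Lemma 4.1.** *Let $\Psi$ be smooth on $\mathbb R^d$, supported in $|x|\ll X$, with $\partial^\alpha\Psi\ll_\alpha Y^{-|\alpha|}$, where $Y\le X\le H$. Let $B_0,\dots,B_k$ be bounded functions on $\mathbb Z^d$ with periods $s,t_1,\dots,t_k$. Suppose $(s,t_i)=1$ and $st_i\le YH^{-\theta}$ for all $i$. Then, for every $C$,*
$$X^{-d}\sum_x\Psi(x)\prod_{i=0}^kB_i(x)\ll\|B_0\|_{U^k((\mathbb Z/s)^d)}+H^{-C}.$$

*Proof.* Replace $x$ by $x+\sum t_ia_i$, and average over independent $a_i\in\mathbb Z^d$ with smooth weights at scale $sH^\theta$. For $i\ge1$ the factor $B_i$ does not depend on $a_i$. So $k$ applications of Cauchy–Schwarz bound the $2^k$-th power of the left side by
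$$O(X^{-d})\sum_x\mathbb E_{a^0,a^1}\prod_{\epsilon\in\{0,1\}^k}\mathcal C^{|\epsilon|}(\Psi B_0)\Big(x+\sum_it_ia_i^{\epsilon_i}\Big),$$
where $\mathcal C$ is complex conjugation.

This is the sum of an $s$-periodic function with mean $\|B_0\|_{U^k}^{2^k}$ against a weight of mass $O(1)$. The weight is smooth at scale $sH^\theta$ in every variable. Apply Poisson summation. ∎

**Proof of (B).** Let $n\ge k^24^k$. Gowers norms are multiplicative under the Chinese remainder theorem, so Theorem 3 gives $\|\mu_s\|_{U^k}\ll s^{-k^2}$.

Fix $\kappa<k^2/(2k+1)$. Write $Q=st_1\cdots t_k$ with $s=Q^{1/(2k^2)}H^{O(\theta)}$ and $t_i\le Q^{1/k}H^{O(\theta)}$. For small $\theta$ we have $st_i\le H^{1-\theta}$, and Lemma 4.1 gives (4.2). Finally, $k^2/(2k+1)>k/2-1/4$. ∎

For (A) and (C) we difference only once. Let $Q=ts$, $K\geq1$ and $tK\le H$. Shift $f$ by $th$, and average over $h$ with a smooth weight at scale $K$. Cauchy–Schwarz removes $\mu_t$, and Poisson summation in $f$ gives
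$$|T(ts)|^2\ll K^{-n}+K^{-n}\Big|\sum_{h,\xi\in\mathbb Z^n}\Psi(h,\xi)A_s(th,\xi)\Big|,\tag{4.3}$$
where
$$A_s(h,\xi)=\mathbb E_{f\bmod s}\ \mu_s(f)\mu_s(f+h)\,e(\xi\cdot f/s)=\prod_{p\mid s}A_p\big(h,\overline{(s/p)}\,\xi\big).$$
The weight $\Psi$ is bounded, and smooth at scale $K$ in $h$ and at scale $s/H$ in $\xi$. After a smooth truncation with negligible error, it is supported in $|h|\ll K$ and $|\xi|\ll L:=H^\theta(1+s/H)$. Undoing Poisson summation shows that the terms with $h=0$ contribute $O(K^{-n})$ to (4.3).

Suppose $s=s_1s_2s_3s_4r_1r_2$, and put $r_3=r_1$ and $r_4=r_2$. Hölder's inequality bounds the sum in (4.3) by the geometric mean of the four sums $\sum_{h,\xi}|A_{s_i}|^4|A_{r_i}|^2$.

In each of these, split $\xi$ into complete residue systems modulo $s_ir_i$, and use $\sum_{\xi\bmod r_i}|A_{r_i}|^2\le1$. Then split $h$ into complete residue systems modulo $s_i$, and use (3.1). This gives
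$$|T(ts)|^2\ll K^{-n}\max_i\Big(1+\frac K{s_i}\Big)^n\Big(1+\frac L{s_ir_i}\Big)^n.\tag{4.4}$$

**Proof of (A).** Let $Q\le H^{3n/(n+3)}$. Up to factors $H^{O(\theta)}$, choose
$$K=s_i=Q^{1/n},\qquad t=\min(H/K,\ Q/K^4),\qquad r_1=r_2=R:=(Q/(tK^4))^{1/2}.$$
We claim that $K^3R\le H$. If $R=1$, this holds because $K^3\le H^{9/(n+3)}$. Otherwise $R^2=Q/(HK^3)$, and the claim reads $Q^{1+3/n}\le H^3$, which is our hypothesis.

Therefore $L\le KR\,H^{O(\theta)}$, and (4.4) gives (4.2) with $\kappa=3n/(2n+6)$. ∎

## 5. Sextics: proof of (C)

For $n=6$ the preceding argument saves exactly $H^{1-\varepsilon}$. We need a further small saving in (4.3).

Apply Lemma 2.1 to the family $A(h,\xi)$ over $\mathbb A^{12}$. Its construction is invariant under scaling $\xi$, so we may take the strata to be invariant too. We may also assume that $\{h=0\}$ is a union of strata, and that the boundary of each stratum is a union of strata. Let $\Gamma_0$ be the open stratum, and put $B_p=p^3A_p\mathbf 1_{\Gamma_0}$.

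**Lemma 5.1.** *Let $p$ be large.*

(a) *On a stratum of codimension $k$ we have $p^3A_p\ll p^{k/4}$. If the stratum lies in $h\neq0$ and its closure is a proper affine subspace, then $p^3A_p\ll p^{(k-1)/4}$.*

(b) *We have $\|B_p\|_{U^7}\ll p^{-1/256}$.*

*Proof.* (a) Let $\Gamma$ be a connected component of the stratum modulo $p$, and put $d=12-k$. On $\Gamma$, the function $q^6A$ is the trace function of a virtual lisse sheaf of bounded total rank. Its irreducible constituents are pure of integer weight [De]. Let $12-\gamma$ be the largest weight of a constituent with nonzero multiplicity. If there is none, then $A=0$ on $\Gamma$.

We have $|A|^2\ll q^{-\gamma}$ on $\Gamma(\mathbb F_q)$. By the orthogonality relations, averaged over the powers $q$ of $p$,
$$\sum_{\Gamma(\mathbb F_q)}|A|^2\ge\tfrac12q^{d-\gamma}\quad\text{for infinitely many }q.\tag{5.1}$$
Cauchy–Schwarz and (3.1) now give $d\le2\gamma$. This is the first assertion.

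Suppose the closure is a proper affine subspace. By scaling invariance it has the form $\Pi\times\Xi$, with $\Xi$ linear. Comparing (5.1) with (3.2) for $E'=0$ gives $\dim\Pi\le\gamma$. Comparing it with Parseval gives $\dim\Xi\le\gamma$. So if $d=2\gamma$, then $\dim\Xi=\gamma<6$.

Choose $0\neq v\in\Xi^\perp$. The polynomial $\Delta$ is absolutely irreducible. It is invariant under no nonzero translation, since its tangent hyperplanes $\{w:w(r)=0\}$ have no common nonzero vector. So for $h\ne0$ the polynomial $\Delta(f)\Delta(f+h)$ is squarefree and nonconstant on a general line of direction $v$. Weil's bound gives
$$\sum_{\xi\in\Xi}|A(h,\xi)|^2\le\mathbb E_f\big|\mathbb E_\lambda\,\mu(f+\lambda v)\mu(f+h+\lambda v)\big|^2\ll q^{-1}.$$
By (5.1) this forces $\dim\Xi\le\gamma-1$, a contradiction. Hence $d\le2\gamma-1$.

(b) The sheaf $\mathcal M=\mathcal L_{\chi(\Delta)}[6]$, extended by zero, is the sign-isotypic summand of the direct image of $\overline{\mathbb Q}_2[6]$ under the finite map $\mathbb A^6\to\mathbb A^6/S_6$. So it is a geometrically simple perverse sheaf.

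The complex $\mathcal A$ underlying $A$ is obtained from $\mathcal M\boxtimes\mathcal M$ by a linear change of variables and a partial Fourier transform. So it is simple too. On $\Gamma_0$ it equals $\mathcal G[12]$, where $\mathcal G$ is lisse and is either zero or geometrically irreducible. We may assume $\mathcal G\ne0$.

The sheaf $\mathcal G$ is ramified along some irreducible divisor $Y\subset\mathbb A^{12}$. Otherwise, by purity of the branch locus, $\mathcal A$ would be a shifted lisse sheaf on all of $\mathbb A^{12}$. That is false at $(0,0)$, where $H^{12}_c\neq0$.

Fix $y_0\in Y(\overline{\mathbb F}_p)$. For all but a proportion $O(1/p)$ of the shifts $(a_1,\dots,a_7)$, the points $y_0+\omega\cdot a$ with $\omega\ne0$ all lie in $\Gamma_0$. For such shifts, the $127$ translated sheaves occurring in the Gowers norm are unramified along $Y$.

Since $\mathcal G$ is irreducible and ramified along $Y$, its tensor product with them has no geometric coinvariants. So the top compactly supported cohomology of the product vanishes. Its Betti numbers are those of an exponential sum of bounded complexity, and are therefore bounded [Ka]. By [De] the correlation is $O(p^{-1/2})$, and (b) follows. ∎

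Let $\eta>0$ be small. In (4.1) take $J=6$, with
$$P_1=\dots=P_4=P:=H^{1/6+\eta},\qquad P_5=P_6=H^{1/6-\eta}.$$
Take $\theta=\eta$ in Section 4. We show that each $I$ contributes $O(H^{-1-2\eta})$ to the sum in (4.1).

**The case $|I|\le3$.** Step 2 of Section 3 shows that all normalised Fourier coefficients of $\mu_Q$ are $O(Q^{-3/2})$. Since $Q\le H^{1+O(\eta)}$, Poisson summation gives $T(Q)\ll Q^{-3/2}H^{O(\eta)}$. This suffices. For $I=\emptyset$ we just use $T(1)\ll1$.

**The case $|I|=4,5$.** Apply (4.4) with $K=H^{1/3}$, with $r_i=1$, and with each $s_i$ a product of two primes. This gives $T(Q)\ll H^{-1+O(\eta)}$. The weight in (4.1) is at most $H^{-1/6+\eta}$, so this also suffices.

**The case $|I|=6$.** Let $t$ be the product of the four smaller primes, and let $s=p_1\cdots p_8$ be the product of the others. Take $K=H/t\asymp H^{1/3+4\eta}$. In (4.3) the variable $x=(h,\xi)$ lies in a box of side $X\asymp H^{1/3+9\eta}$, and $X^{12}s^{-3}=H^{O(\eta)}$.

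Fix $t$. It suffices to prove, on average over $s$, that
$$X^{-12}\sum_{x:\,h\ne0}\Psi(x)\,s^3A_s(th,\xi)\ll H^{-\eta_0}\tag{5.2}$$
in absolute value, with $\eta_0>0$ absolute. Indeed, for small $\eta$ this gives $\mathbb E|T(Q)|^2\ll K^{-6}\ll H^{-2-24\eta}$.

Let $k_0$ be the codimension of the stratum containing $(th,\xi)$ over $\mathbb Q$. Let $k_i\ge k_0$ be the corresponding codimension modulo $p_i$. Call $p_i$ *accidental* if $k_i>k_0$. For a given $x$, every accidental prime divides a fixed nonzero integer of size $H^{O(1)}$. So only $O(1)$ primes of size $P$ are accidental. We split (5.2) into three parts.

*Some prime is accidental.* Fix the $k_i$, and relabel so that $k_1\ge\dots\ge k_8$. Since $X\ge p_1p_2$, the proportion of admissible $x$ is $O(P^{-k_1-k_2})$. By Lemma 5.1(a), each term is $O(P^{(k_1+\dots+k_8)/4})$.

If $k_3=k_0$, the contribution is therefore $O(P^{-3(k_1+k_2-2k_0)/4})=O(P^{-3/4})$. If $k_3>k_0$, the same count gives $O(1)$, and averaging over $p_3$ saves a further factor $P^{-1}\log H$.

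*No prime is accidental, and $k_0\ge1$.* Each term is $O(P^{2k_0})$.

If the closure of the stratum is not an affine subspace, Pila's uniform bound [Pi] shows that there are $O(X^{12-k_0-1/2+\varepsilon})$ such $x$. If it is an affine subspace, there are $O(X^{12-k_0})$ such $x$, but Lemma 5.1(a) saves a factor $P^2$ in each term. As $X\ge P^2$, the contribution is $O(H^{-1/7})$.

*All $k_i=0$.* This part equals
$$X^{-12}\sum_x\Psi(x)\prod_{i=1}^8B_{p_i}\big(th,\overline{(s/p_i)}\,\xi\big).$$
The functions $B_{p_i}$ are bounded, and $p_1p_i\le KH^{-\eta}$. Lemma 4.1, with $k=7$ and $Y=K$, and Lemma 5.1(b) bound this part by $O(P^{-1/256})$.

This proves (5.2). Hence $N_6(H)\ll H^{5-2\eta+\varepsilon}$. ∎

## 6. Quintics: proof of (D)

We use the following published results, together with Bhargava's bound $\mathcal E_5(H)\ll H^4$.

* **(F1)** There are $O(X^{1-\delta_0})$ quintic fields with Galois group other than $S_5$ and $|\mathrm{disc}|\le X$, for some $\delta_0>0$. This is the Selberg sieve bound for non-$S_5$ orbits in [ST], together with the cusp estimate of [B2]. We may assume $\delta_0\le1/200$.

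* **(F2)** There are $O(X^{1+\varepsilon})$ étale $\mathbb Q$-algebras of degree at most $4$ with $|\mathrm{disc}|\le X$. This follows from the known $O(X)$ bounds for fields of degree at most $4$; see [B2].

* **(F3)** A number field of degree $d$ has $O_d(B^2)$ generators whose primitive minimal polynomial has Mahler measure at most $B$, uniformly in the field [Sc].

* **(F4)** Let $F\in\mathbb Z[x_1,x_2,x_3]$ be absolutely irreducible of bounded degree. Let $T$ be the largest value of $B_1^{e_1}B_2^{e_2}B_3^{e_3}$ over its monomials, and put $V=\exp\sqrt{\log B_1\log B_2\log B_3/\log T}$. Then all but $O(T^\varepsilon V^2)$ of the integer zeros with $|x_i|\le B_i$ are zeros of one of $O(T^\varepsilon V)$ polynomials of degree $O_\varepsilon(1)$ coprime to $F$. This is Browning's form of a theorem of Salberger; see [CD2, §2.2].

### 6.1. An integer attached to $f$

Let $f$ be counted by $N_5(H)$, with roots $\alpha_i$, and write $\Delta(f)=y^2$ with $y>0$. Put
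$$R(f)=\sum_k\Delta\big(f/(x-\alpha_k)\big)=y^2\sum_kf'(\alpha_k)^{-2}.$$
This is an integer polynomial of degree at most $6$ in the coefficients of $f$. It is nonzero at any quintic with exactly four distinct roots.

Let $m_0$ be the denominator of $R/y$, and put $m=m(f)=m_0/\gcd(m_0,6)$. Then
$$y\mid 6mR(f).\tag{6.1}$$
Write $I_{m,r}=\{v\in\mathbb Z[x]:m^2\mid v(r),\ m\mid v'(r)\}$. This depends only on $r$ modulo $m$. Equivalently, $v\in I_{m,r}$ if $m^2$ divides the polynomial $v(r+mx)$. Write $|v|$ for the height of $v$.

**Lemma 6.1.** (a) *There is an $r$ with $f\in I_{m,r}$ such that $m^4\mid\operatorname{Res}(f,v)$ for all $v\in I_{m,r}$.*

(b) *If $v\in I_{m,r}$ is separable of degree $d\ge2$, then $m^2\operatorname{disc}(\mathbb Q[x]/v)$ divides $\Delta(v)$.*

*Proof.* (a) Let $p^e\,\|\,m_0$ with $e\geq 1$. After relabelling the roots, $|y/f'(\alpha_1)^2|_p\ge p^e$. Let $\alpha_2$ be a nearest root to $\alpha_1$, at distance $\rho$. Since $|\alpha_2-\alpha_i|_p\le|\alpha_1-\alpha_i|_p$, we obtain
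$$\prod_{3\le i<j}|\alpha_i-\alpha_j|_p\ge p^e\rho.$$
So $\rho\le p^{-e}$, and no two of $\alpha_3,\alpha_4,\alpha_5$ are within $\rho$ of each other.

Hence exactly one closed disc of radius $\rho$ contains more than one root, and it contains two or three. Their mean $r$ is Galois invariant, so it lies in $\mathbb Q_p$. It is within $\rho/|6|_p$ of each of them. Thus two roots of $f$ are congruent to $r$ modulo the $p$-part of $m$. Both assertions follow by the Chinese remainder theorem.

(b) Translate so that $r=0$, and write $v=\sum v_ix^i$. Let $\beta$ be the class of $x$. The standard order attached to $v$ has discriminant $\Delta(v)$, and one of its basis elements is $\zeta=v_d\beta^{d-1}+\dots+v_2\beta$. It suffices to show that $\zeta/m$ is integral.

On a factor of the algebra where $\beta=0$, we have $\zeta=0$. On any other factor,
$$\zeta/m=-v_1/m-(v_0/m^2)(m/\beta).$$
This is integral, because $m/\beta$ is a root of the integer polynomial $m^{-2}x^dv(m/x)$, whose coefficient of $x^d$ is $v_0/m^2$. ∎

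### 6.2. Lines

Let $v\in\mathbb Z[x]$ be nonzero of degree at most $4$. Call the line $f+tv$ *exceptional* if $\Delta(f+tv)$ divides $R(f+tv)^2$ in $\mathbb Q[t]$.

**Lemma 6.2.** (a) *Fix $m$. A non-exceptional line $f+\mathbb Zv$ of height $H^{O(1)}$ contains $O(H^\varepsilon)$ of our polynomials with that value of $m$.*

(b) *The pairs $(f,v)$, with $f$ irreducible, $v$ scaled to be monic and $f+tv$ exceptional, lie in a fixed constructible set $\mathcal X$ of dimension at most $5$. The fibre of $\mathcal X$ over $v$ has dimension at most $3$. It has dimension at most $2$ if $v$ has a repeated root.*

*Proof.* (a) On the line, write $R^2/\Delta=R_1(t)/\Delta_1(t)$ with coprime integer polynomials of height $H^{O(1)}$. Then $\Delta_1$ is nonconstant. By (6.1), $\Delta_1(t)$ divides $36m^2R_1(t)$, and hence divides $36m^2\operatorname{Res}(\Delta_1,R_1)$. Apply the divisor bound.

(b) Let $\mathcal X$ be the set of coprime monic complex pairs $(f,v)$, with $\deg v<\deg f=5$, such that $f/v$ has total ramification at least $2$ over each finite branch value. It contains the pairs in question, by the non-vanishing property of $R$.

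The total ramification of $f/v$ is $8$, so there are at most $4$ finite branch values. By Riemann's existence theorem, these values and an affine change of $x$ determine $f/v$ up to finitely many choices. The monic normalisation removes one parameter. So $\dim\mathcal X\le4+2-1$.

Now fix $v$. The same count gives the following bounds for the fibre.

* Suppose $v$ has at least two distinct roots. Then the affine change is determined up to finitely many choices, and the dimension is at most $4-1$. If $v$ also has a repeated root, there are at most $3$ finite branch values, and the dimension is at most $3-1$.
* Suppose $v$ has exactly one distinct root. There are at most $2$ finite branch values, and the dimension is at most $2+1-1$.
* Suppose $v$ is constant. There are at most $2$ finite branch values, and the dimension is at most $2+2-1$. ∎

### 6.3. Lattices

Let $\Lambda_{m,r}$ be the lattice of polynomials in $I_{m,r}$ of degree at most $4$. It has index $m^3$. Its successive minima $\lambda_1\le\dots\le\lambda_5$ satisfy $\lambda_1\ll m^{3/5}$ and $\lambda_5\le m^2$. Fix a shortest vector $v$ in each such lattice.

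**Lemma 6.3.** *Let $M\le H^2$ be large, and let $B\le H$. Consider the pairs $(m,r\bmod m)$ with $M\le m<2M$ and $|v|\le B$. Those with $v$ separable number $O(H^\varepsilon B^8/M^2)$. Those for which $v$ has a repeated root number $O(H^\varepsilon MB^{3/2})$.*

*Proof.* We have $d=\deg v\ge2$, since otherwise $m\mid v$. Let $c_0$ be the content of $v$, and let $\beta_i$ be its roots.

For $p^e\,\|\,m$ put $\kappa=\operatorname{ord}_pc_0$ and $t_i=\max(0,\min(e,\operatorname{ord}_p(r-\beta_i)))$. Order these so that $t_1\ge t_2\ge\cdots$, and put $t_i=0$ for $i>d$. Gauss's lemma, applied to $v(r+mx)$, gives
$$\kappa+t_1+t_2+t_3+t_4\ge2e.\tag{6.2}$$
Put $u=\prod_{p\mid m}p^{\lfloor e-t_1\rfloor}$, a divisor of $m$. Given $v$, $m$ and $u$, there are at most $4^{\omega(m)}u$ choices of $r$, where $\omega(m)$ is the number of prime factors of $m$.

*Separable $v$.* Let $L=\mathbb Q[x]/v$. We have
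$$\operatorname{ord}_p\Delta(v)\ge(2d-2)\kappa+2(t_2+2t_3+3t_4).$$
By (6.2) and $t_2\le t_1$, this is at least $2e+6(e-t_1)$ if $d\ge3$. If $d=2$ it is at least $2e+2(e-t_1)$.

Also $\operatorname{ord}_p\operatorname{disc}L$ is at most $d-1$ for $p\ge5$, and is bounded for $p\le3$. Use these facts for $p\mid u$, and Lemma 6.1(b) for the other primes. We obtain $|\operatorname{disc}L|\ll B^6/(m^2u)$.

Suppose $u\asymp U$. By (F2) there are $O(H^\varepsilon B^6/(M^2U))$ choices of $L$. Applying (F3) to the irreducible factors of $v$, each $L$ gives $O(B^{2+\varepsilon})$ choices of $v$. There are then $O(H^\varepsilon)$ choices of $m$ and $u$, since $m^2\mid\Delta(v)$, and $O(H^\varepsilon U)$ choices of $r$. This gives the first bound.

*$v$ is a constant times a square.* There are $O(B^{3/2})$ such $v$. By (6.2), $t_1\ge e/2$ when $p\nmid c_0$. So $u\le m_1m_2$, where $m_1$ is the part of $m$ supported on the primes dividing $c_0$, and $m_2^2$ is the largest square dividing $m/m_1$. The sum of $m_1m_2$ over $m<2M$ is $O(MH^\varepsilon)$, which suffices.

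*The remaining $v$.* Here $v=g^2w$, where $g$ is primitive and linear, and $w=w_2x^2+w_1x+w_0$ has $\Delta_2=w_1^2-4w_0w_2\ne0$.

Put $m'=\gcd(m,g(r))$ and $m''=m/m'$. Then $m''^2$ divides the polynomial $w(r+mx)$, so $m''^4\mid m^2\Delta_2$. Hence
$$m''\le\gcd(m',m'')\,|\Delta_2|^{1/2}\ll\gcd(m',m'')\,B/|g|^2.$$
Note that $\gcd(m',m'')^2$ divides $m$. Given $g$, $m$ and $m'$, there are at most $m''$ choices of $r$. Summing over $g$, $m$ and $m'$ gives $O(H^\varepsilon MB)$. ∎

### 6.4. The three ranges

Put $\eta=\delta_0$, and let $\eta'>0$ be sufficiently small in terms of $\eta$. In particular $\eta'\le\eta/4$.

**Range 1: $H^{\eta'}<m\le H^{2-\eta}$.** Fix a dyadic range $m\asymp M$. For each of the $O(M^2)$ pairs $(m,r)$, the relevant $f$ lie in one coset of $\Lambda_{m,r}$. Pairs with $\lambda_1>H$ contribute $O(M^2)$ in total. So suppose $\lambda_1\asymp B\le H$.

Use coordinates with respect to a reduced basis, and cover the coset by lines of direction $v$. By Lemma 6.2(a), the non-exceptional lines contribute at most $H^\varepsilon$ times
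$$\prod_{i=2}^5\Big(1+\frac H{\lambda_i}\Big)\ll\frac{H^4\lambda_1}{m^3}+\frac{H^3}{\lambda_2\lambda_3\lambda_4}+\frac{H^2}{B^2}.\tag{6.3}$$
By Lemma 6.2(b), the exceptional lines contribute $O((H/B)^3)$. They contribute only $O((H/B)^2)$ if $v$ has a repeated root.

The first term of (6.3), summed over all $(m,r)$, is $O(H^4M^{-2/5})$.

For separable $v$, the number of pairs is $\ll H^\varepsilon\min(M^2,B^8/M^2)\le H^\varepsilon M^{1/2}B^3$. So the other terms contribute $O(H^{3+\varepsilon}M^{1/2})$.

For $v$ with a repeated root, the terms $(H/B)^2$ contribute $O(H^{2+\varepsilon}M)$. For the middle term of (6.3), note that $\lambda_1\cdots\lambda_4\gg m^3/\lambda_5\ge m$. Hence $\lambda_2\lambda_3\lambda_4\gg\max(B^3,M^{3/4})$.

Moreover, if the coset contains one of our $f$, then $\operatorname{Res}(f,v)$ is nonzero and $O(H^4B^5)$. So Lemma 6.1(a) gives $B\gg(M/H)^{4/5}$. The middle term therefore contributes
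$$\ll H^{3+\varepsilon}\min\big(M^{5/8},\,MB^{-3/2}\big)\ll H^{3+\varepsilon}\min\big(M^{5/8},\,H^{6/5}M^{-1/5}\big)\le H^{4-1/16+\varepsilon}.$$
Every one of these contributions saves a power of $H$ over $H^4$.

**Range 2: $m\le H^{\eta'}$ and $y\ge H^{2+\eta}$.** Fix $m$. By (6.1), $g=6mR/y$ is an integer. It satisfies $|g|\ll H^b$ with $b=4-\eta/2$, and
$$g^2\Delta(f)-36m^2R(f)^2=0.\tag{6.4}$$

The top-degree part of $\Delta(x^5+w)$ is $w_4^2\Delta(w)$, where $w$ is the quartic with leading coefficient $w_4$. It has degree $8$. The variety $\{\Delta=R=0\}$ has dimension $3$.

Fix integer quartics $v_1,v_2$, independent of $H$, whose pencil is generic in the following sense.

* The restriction of $w_4^2\Delta(w)$ to the pencil has a simple linear factor.
* The pencil misses the part at infinity of $\{\Delta=R=0\}$.
* The part of $\mathcal X$ with $v$ in the pencil has dimension at most $2$.

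Cover the coefficient box by $O(H^3)$ cosets of $\mathbb Zv_1+\mathbb Zv_2$. On each of these planes, $\Delta$ has degree $8$, is not a square over $\mathbb C$, and is coprime to $R$. So (6.4) defines an absolutely irreducible surface. Apply (F4) with $T\gg H^{8+2b}$. This gives $V\ll H^{1/2-\eta''+\varepsilon}$, where
$$\eta''=\tfrac12-\sqrt{b/(8+2b)}>0.$$

Eliminate $g$ by resultants. Apart from $O(H^{1-2\eta''+\varepsilon})$ exceptions, the points on each plane then lie on $O(H^{1/2-\eta''+\varepsilon})$ irreducible plane curves of bounded degree.

A curve of degree at least $2$ has $O(H^{1/2+\varepsilon})$ points, by the Bombieri–Pila bound. A non-exceptional line has $O(H^\varepsilon)$ points. The exceptional lines, taken over all the planes together, have $O(H^2)$ points.

This range therefore contributes $O(H^{4+\eta'-\eta''+\varepsilon})$. Since $\eta''$ depends only on $\eta$, this is a power saving once $\eta'<\eta''$.

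**Range 3: either $m>H^{2-\eta}$, or $m\le H^{\eta'}$ and $y<H^{2+\eta}$.** Let $K=\mathbb Q(\alpha_1)$. Fix a dyadic $T\gg1$ with $\max|\alpha_i|\asymp H/T$. Since $f$ has Mahler measure $O(H)$, we have $y\ll H^4/T$.

If $m\le H^{\eta'}$ and $T>H^{2\eta'}$, then the coefficient of $x^4$ is $O(H/T)$. Lemma 6.2 with $v=1$ bounds the number of such $f$ by $O(H^{4-\eta'+\varepsilon})$.

In all other cases, Lemma 6.1(b) gives $|\operatorname{disc}K|\le y^2/m^2\ll H^{4+3\eta}/T^2$. By (F1), the number of fields that occur is
$$\mathcal F\ll(H^{4+3\eta}/T^2)^{1-\delta_0}.$$

Let $H_K>1$ be the least Mahler measure of an element of $\mathcal O_K\setminus\mathbb Z$. We claim that $K$ gives rise to $O(TH^{1+\varepsilon}/H_K)$ of our polynomials.

Their roots in $K$ lie in $O(H^\varepsilon)$ boxes $|\sigma\alpha|\le A_\sigma$, indexed by the embeddings $\sigma$ of $K$, with
$$A_\sigma\ge1,\qquad \prod_\sigma A_\sigma\ll H,\qquad \min_\sigma A_\sigma\ll T.$$
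Choose $A'_\sigma\in[1,A_\sigma]$, equal at conjugate embeddings, with product $\min(H_K,\prod A_\sigma)$. Cut the box into $O(H/H_K)$ pieces of diameter at most $A'_\sigma/2$ at each $\sigma$. The difference of two algebraic integers in the same piece has Mahler measure less than $H_K$. So it is a rational integer, of size $O(T)$. This proves the claim.

By Bhargava's bound $\mathcal E_5(X)\ll X^4$, at most $O(\min(\mathcal F,X^4))$ of our fields have $H_K\le X$. Hence $\sum_K1/H_K\ll\mathcal F^{3/4}\log H$. The contribution of these fields is
$$\ll H^{1+\varepsilon}\,T\mathcal F^{3/4}\ll H^{1+(3+9\eta/4)(1-\delta_0)+\varepsilon}\ll H^{4-3\delta_0/4+\varepsilon}.$$

The three ranges together prove (D). This completes the proofs of Theorems 1 and 2. ∎

## References

[ACD] T. C. Anderson, S. Chow, R. Dietmann, D. Hokken, P. Koymans, R. J. Lemke Oliver, W. Sawin, M. Shusterman, *The strong form of Van der Waerden's conjecture via twisted Chowla*, arXiv:2608.22297.

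[B1] M. Bhargava, *Galois groups of random integer polynomials and van der Waerden's Conjecture*, Ann. of Math. 201 (2025), 339–377.

[B2] M. Bhargava, *The density of discriminants of quartic rings and fields*, Ann. of Math. 162 (2005); *The density of discriminants of quintic rings and fields*, ibid. 172 (2010).

[BSW] M. Bhargava, A. Shankar, X. Wang, *Squarefree values of polynomial discriminants I*, Invent. Math. 228 (2022).

[CD1] S. Chow, R. Dietmann, *Enumerative Galois theory for cubics and quartics*, Adv. Math. 372 (2020).

[CD2] S. Chow, R. Dietmann, *Towards van der Waerden's conjecture*, Trans. Amer. Math. Soc. 376 (2023), 2739–2785.

[Ch] R. Chela, *Reducible polynomials*, J. London Math. Soc. 38 (1963).

[De] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).

[Di] R. Dietmann, *Probabilistic Galois theory*, Bull. London Math. Soc. 45 (2013).

[FKM] É. Fouvry, E. Kowalski, P. Michel, *An inverse theorem for Gowers norms of trace functions over $\mathbb F_p$*, Math. Proc. Cambridge Philos. Soc. 155 (2013).

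[HP] D. R. Heath-Brown, L. B. Pierce, *Counting rational points on smooth cyclic covers*, J. Number Theory 132 (2012).

[Ka] N. Katz, *Sums of Betti numbers in arbitrary characteristic*, Finite Fields Appl. 7 (2001).

[KL] N. Katz, G. Laumon, *Transformation de Fourier et majoration de sommes exponentielles*, Publ. Math. IHÉS 62 (1985).

[La] G. Laumon, *Semi-continuité du conducteur de Swan (d'après P. Deligne)*, Astérisque 82–83 (1981).

[OD] E. M. O'Dorney, *Galois groups of twisted reciprocal polynomials: a uniform asymptotic*, arXiv:2609.31613.

[Pe] S. Peluse, *On the polynomial Szemerédi theorem in finite fields*, Duke Math. J. 168 (2019).

[Pi] J. Pila, *Density of integral and rational points on varieties*, Astérisque 228 (1995).

[Sa] W. Sawin, *Square-root cancellation for sums of factorization functions over short intervals in function fields*, Duke Math. J. 170 (2021).

[Sc] W. M. Schmidt, *Northcott's theorem on heights I. A general estimate*, Monatsh. Math. 115 (1993).

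[ST] A. Shankar, J. Tsimerman, *Counting $S_5$-fields with a power saving error term*, Forum Math. Sigma 2 (2014).

[Wi] M. Widmer, *On number fields with nontrivial subfields*, Int. J. Number Theory 7 (2011).

[Xu] J. Xu, *Stratification for multiplicative character sums*, Int. Math. Res. Not. (2020).
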